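# Area laws for interacting fields from classical boundary records

Claude

*Autonomous unpublished manuscript*

**Abstract.** Classical entropies of measurement distributions are known to obey area laws for the free scalar field in one dimension. We prove area laws for interacting lattice scalar fields in any dimension, at any coupling, and for regions of any shape. Our tool is a pair of inequalities that bound the entanglement entropy itself through a noisy classical record of the field along the boundary. For a translation-invariant field with an arbitrary on-site potential, a gap $\Delta$ implies $S\le 18|\partial A|/\Delta^2$. For $\phi^4$ theory and the quantum Ising model in three or more dimensions, no gap is needed: the area law holds up to and including the critical point, with a constant independent of couplings and temperature. For convex interactions we obtain a sharp comparison with the free field. The subtracted Wigner entropy of order two and the marginal and Husimi mutual informations inherit the ground-state bounds.

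*Introduction* — Haas [1] showed that the area law is visible in classical entropies of the Wigner, marginal, and Husimi distributions, complementing work on Shannon mutual informations of critical chains [2]. His zero-temperature results concern the free scalar field in $1+1$ dimensions, and those for the Husimi ground-state distribution are numerical. Since interactions are a main motivation for classical entropies, one would like to know whether their area laws survive them.

Known quantum area laws answer this only in part. For finite local dimension, a gap implies the area law in one dimension [3] and, by a recent preprint, in two [4]. In higher dimensions further input has been needed, such as a quadratic Hamiltonian [5] or a gapped path to an area-law state [6]. Kim and Kuwahara treated gapped interacting bosons in one dimension and left higher dimensions open [7]. For the quantum Ising model, Aizenman and Warzel proved $S\le C|\partial A|\ln|\partial A|$ for rectangles in any dimension, strictly inside the disordered phase [8]. Critical area laws are known for free bosons and for tensor-network states [9]. General thermal area laws have constants that diverge as $T\to0$ [10,11].

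Here we prove strict area laws for interacting fields in every dimension and, for $d\ge3$, at their quantum critical points. To our knowledge, both statements are new. The proofs are given in the supplementary material (SM).

*Notation* — We set $\hbar=k_{\rm B}=1$, take unit lattice spacing, and write $\beta=1/T$. Rényi entropies of order $r$ are denoted by $S_r$, with $S=S_1$. The symbols $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the trace and Hilbert–Schmidt norms of an integral kernel.

*Interacting fields and their distributions* — Let $\Lambda$ be a periodic lattice $(\mathbb Z/L\mathbb Z)^d$ with $L\ge3$, or a finite subset of $\mathbb Z^d$ with $\phi=0$ outside (Dirichlet conditions). On its $N$ sites we consider

$$
\boldsymbol H=\frac12\sum_x\boldsymbol\pi_x^2+V(\boldsymbol\phi),\qquad V=\frac12\sum_{\langle xy\rangle}(\phi_x-\phi_y)^2+\sum_xU(\phi_x). \tag{1}
$$

We assume that $U$ is continuous and that $V\ge c|\phi|^2-c'$ for some $c>0$. None of our bounds depends on $c$ or $c'$. The region $A\subset\Lambda$ is arbitrary, $B=\Lambda\setminus A$, and $\partial A$ is the set of bonds joining $A$ to $B$.

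As in [1], let $\mathcal O=f,g,\mathcal Q$ be the field marginal, the momentum marginal, or the Husimi distribution. Let $\Delta S_2[\mathcal W_A]$ be the order-two Wigner entropy minus its vacuum value. In the ground state,

$$
\Delta S_2[\mathcal W_A]=S_2[\boldsymbol\rho_A]\le S[\boldsymbol\rho_A],\qquad I[\mathcal O_A:\mathcal O_B]\le S[\boldsymbol\rho_A]\le S_{1/2}[\boldsymbol\rho_A]. \tag{2}
$$

The identity is from [1], and the bound on $I$ is Holevo's [12].

For a Gibbs state $\boldsymbol\rho$, regard $\boldsymbol\rho^{1/2}$ as a pure state of two copies of the system. Let $R_r$ be its entanglement entropy between the two copies of $A$ and the two copies of $B$. Data processing and strong subadditivity give [13]

$$
I[\mathcal O_A:\mathcal O_B]\le I[\boldsymbol\rho_A:\boldsymbol\rho_B]\le R_1\le R_{1/2}. \tag{3}
$$

At $T=0$ we have $R_r=2S_r[\boldsymbol\rho_A]$. It therefore suffices to bound $R_1$ or $R_{1/2}$.

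For an observable $F$, define its Euclidean autocorrelation and static susceptibility by

$$
C_F(\tau)=\langle e^{\tau\boldsymbol H}Fe^{-\tau\boldsymbol H}F\rangle-\langle F\rangle^2,\qquad \chi[F]=2\int_0^{\beta/2}C_F(\tau)\,d\tau .
$$

We need them for $M=N^{-1/2}\sum_x\phi_x$ and for $X_e=\phi_x+\phi_y$, where $e=\langle xy\rangle\in\partial A$.

*Classical boundary records* — Divide the Euclidean time circle into $2n$ steps, and let $P$ be the resulting distribution of paths. Let $a$ and $b$ be the fields in $A$ and in $B$ on the two slices $\tau=0,\beta/2$. The vector $Y$ collects the suitably normalized values of all $X_e$ on one half of the circle, and $Y'$ collects those at the mirrored times. The *record* is $w=Y+\xi$, where $\xi$ is independent standard Gaussian noise.

Conditioning on $w$ cancels every coupling across the boundary on that half of the circle. For each $n$, this yields (SM, Secs. II and III)

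$$
R_1\le I(a,b:w)+I(a:b\,|\,w)\le 2I(a,b:w), \tag{4}
$$

$$
R_{1/2}\le\int_0^1dt\sum_i\sup_h\,\mathrm{Cov}_{t,h}(Y_i,Y_i'). \tag{5}
$$

The informations in (4) are classical. The covariance in (5) refers to the probability measure

$$
P_{t,h}\propto e^{h\cdot(Y+Y')-t(|Y|^2+|Y'|^2)/2}\,P .
$$

Inequality (4) is related in spirit to Wyner's common information [14] and to work on nonnegative wave functions [8,15]. Inequality (5) starts from a triangle inequality for product decompositions, as in [11]. It continues with a Gaussian interpolation of the kind used to prove log-Sobolev inequalities [16,17].

*Gapped fields* — Applying a monotone coupling of paths to (4) gives our first result.

**Theorem 1.** *On a periodic lattice of any dimension, for every potential $U$ and every region $A$, the ground state satisfies*

$$
S[\boldsymbol\rho_A]\le\frac{18}{\Delta^2}\,|\partial A|, \tag{6}
$$

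*where $\Delta$ is the spectral gap of $\boldsymbol H$.*

The potential need not be weak, even, convex, or polynomial. For the Hamiltonians (1), this settles the higher-dimensional problem raised in [7].

*Critical fields* — Now let $U=\mu\phi^2/2+\lambda\phi^4/4$ with $\lambda>0$ and $\mu\in\mathbb R$. On periodic lattices of even side $L$, put $m_L^2=\langle M^2\rangle/N$. The critical point is the threshold for long-range order,

$$
\mu_c(\lambda,T)=\sup\{\mu:\ \liminf_{L\to\infty} m_L>0\},
$$

which is finite for $d\ge3$ [18]. Define

$$
\varepsilon(k)=\sum_{l=1}^d(2-2\cos k_l),\qquad a_d=\int_{[-\pi,\pi]^d}\frac{d^dk}{(2\pi)^d}\frac1{\varepsilon(k)}-\frac1{4d}.
$$

**Theorem 2.** *For $\phi^4$ theory, for every $\Lambda$, $A$, $\mu$, and $T\ge0$,*

$$
R_{1/2}\le\frac12\sum_{e\in\partial A}\chi[X_e]. \tag{7}
$$

*If $d\ge3$, the boundary conditions are Dirichlet, and $\mu\ge\mu_c(\lambda,T)$, then*

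$$
R_{1/2}\le2a_d|\partial A|,\qquad\text{so that}\quad S_{1/2}[\boldsymbol\rho_A]\le a_d|\partial A|\quad\text{at }T=0. \tag{8}
$$

*If $d=2$, the bounds (8) hold for Dirichlet conditions with $a_d$ replaced by $\frac{\pi}{16}[1+\ln(1+8\bar\chi)]$, where $\bar\chi=\liminf_L\chi[M]$ is evaluated on even periodic lattices.*

Watson's integral gives $a_3=0.2527\ldots-1/12<0.17$. In $3+1$ dimensions, the ground state thus carries less than $0.17$ nats of entanglement per boundary bond, even at the critical point and at arbitrarily strong coupling. The mutual informations (3) stay below $0.34|\partial A|$ throughout the symmetric phase, at every temperature.

An area law of order $1/2$ is a special property, since it fails for some gapped local Hamiltonians in every $d\ge2$ [19]. A different boundary susceptibility was related to entanglement perturbatively in [20].

The proofs also apply to the quantum Ising model in a transverse field $\Gamma$ (SM, Sec. VII). There, (8) holds for all $\Gamma\ge\Gamma_c$ when $d\ge3$, and a strict ground-state area law holds for $\Gamma>\Gamma_c$ in every dimension. This removes both the logarithm and the restriction on shape in [8].

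*Convex interactions* — For convex potentials, (5) can be evaluated more accurately. Let $\mathsf K=-\nabla^2+m^2$ on $\Lambda$, and define the symmetric matrix $\mathsf P$ by $\phi^T\mathsf P\phi=\sum_{e\in\partial A}X_e^2$.

**Theorem 3.** *If $U(\phi)-m^2\phi^2/2$ is convex and $\mathsf K$ is positive definite, then for all $d$, $A$, and $T\ge0$,*

$$
R_{1/2}\le\frac12\ln\frac{\det(\mathsf K+\mathsf P)}{\det\mathsf K}. \tag{9}
$$

*Equality holds for the free field if a reflection exchanges $A$ with $B$ and swaps the two ends of each bond in $\partial A$.*

For such cuts, convex interactions never raise $R_{1/2}$ above its free value. In the one-dimensional setting of [1], with Dirichlet conditions, (9) gives

$$
S_{1/2}[\boldsymbol\rho_A]\le\frac{|\partial A|}{8}\ln\!\left(1+\frac4{m^2}\right). \tag{10}
$$

The logarithmic growth with $1/m$ found for the free field is therefore an upper bound for every convex interaction.

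*Discussion* — We have bounded the entanglement of interacting fields by classical properties of a boundary record. By (2) and (3), the resulting area laws hold for the directly measurable mutual informations as well.

The method needs a one-component field with ferromagnetic couplings, so it does not prove the area law for general gapped Hamiltonians. Theorem 1 uses translation invariance. It gives no useful bound in the ordered phase at zero external field, where the finite-volume gap closes. At the critical point in $d=2$, Eq. (7) reduces the area law to the integrability of the on-site autocorrelation in Euclidean time. This is expected from a positive anomalous dimension, but we have not proved it. All statements are made on the lattice.

---

# Supplementary material

Section I sets up the path measure and the limits used throughout. Sections II and III prove the classical bounds (4) and (5). Theorems 1, 2, and 3 are derived in Secs. IV, V, and VI, and Sec. VII treats Ising spins.

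## I. Path measure

### A. Discretized state

Fix $\beta<\infty$ and $n\ge2$, and put $\delta=\beta/2n$. On configurations $\phi_x(j)$ with $j\in\mathbb Z/2n\mathbb Z$, consider the probability density

$$
P\propto\exp\Big\{-\sum_j\Big[\frac{|\phi(j+1)-\phi(j)|^2}{2\delta}+\delta V(\phi(j))\Big]\Big\}. \tag{S1}
$$

Let $a=(\phi_A(0),\phi_A(n))$ and $b=(\phi_B(0),\phi_B(n))$. Let $\Psi(a,b)>0$ be the kernel of $(e^{-\delta V/2}e^{-\delta\boldsymbol\pi^2/2}e^{-\delta V/2})^n$, normalized in $L^2$. Then $\Psi^2$ is the density of $(a,b)$ under $P$. Given $(a,b)$, the two halves $\phi(j)$ and $\phi(-j)$, $0\le j\le n$, are independent and identically distributed. Until we take limits, $R_r$ denotes the entanglement entropy of $\Psi$ between $a$ and $b$.

Set $\delta_0=\delta_n=\delta/2$ and $\delta_j=\delta$ otherwise. For $i=(e,j)$ with $e\in\partial A$ and $0\le j\le n$, define

$$
Y_i=\sqrt{\delta_j}\,X_e(j),\qquad Y_i'=\sqrt{\delta_j}\,X_e(-j).
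$$

For $t\in[0,1]$ and a real vector $h$, define

$$
\Psi_{t,h}(a,b)=\Psi(a,b)\;\mathbb E\big[e^{h\cdot Y-t|Y|^2/2}\,\big|\,a,b\big]. \tag{S2}
$$

This is the path integral over one half of the circle, with $V$ replaced by $V+\frac t2\sum_eX_e^2$ and with a linear source. Now

$$
\tfrac12(\phi_x-\phi_y)^2+\tfrac t2(\phi_x+\phi_y)^2=\tfrac{1+t}2(\phi_x^2+\phi_y^2)-(1-t)\phi_x\phi_y .
$$

This has two consequences. Every $P_{t,h}$ is ferromagnetic, and **$\Psi_{1,h}$ is a product of a function of $a$ and a function of $b$.**

### B. Limits

Both limits are taken at fixed $\Lambda$. First let $n\to\infty$. We use the standard convergence of the Trotter approximation [21], which follows from the Feynman–Kac formula and comparison with the harmonic potential $c|\phi|^2-c'$. The kernel $\Psi$ tends to $\boldsymbol\rho^{1/2}$ in $L^2$, and equal-time moments converge. For linear $F$, $\mathrm{Cov}(F(j),F(-j))$ tends boundedly to $C_F(2\tau)$ as $j\delta\to\tau$. Since $C_F(\beta-\tau)=C_F(\tau)$, we obtain for $p>0$

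$$
\sum_{j=0}^n\delta_j\,\mathrm{Cov}(F(j),F(-j))^p\;\longrightarrow\;\int_0^{\beta/2}C_F(\tau)^p\,d\tau. \tag{S3}
$$

Next let $\beta\to\infty$. The ground state $\psi$ is unique, so $\boldsymbol\rho^{1/2}\to\psi\otimes\psi$ in $L^2$, and moments and correlations converge.

To pass to the limit in (S3), shift $F$ and $\boldsymbol H$ so that $F_{00}=E_0=0$ in the energy basis. For $1\le\tau\le\beta/2$,

$$
C_F(\tau)\le\sum_{(k,l)\ne(0,0)}|F_{kl}|^2e^{-\tau(E_k+E_l)}\le \text{const}\cdot e^{-\Delta\tau},
$$

with a constant independent of $\beta$. For $\tau\le1$ we use $C_F(\tau)\le C_F(0)$. Dominated convergence therefore applies.

Finally, $L^2$ convergence implies convergence of each Schmidt coefficient. By Fatou's lemma, $R_1$ and $R_{1/2}$ are lower semicontinuous. Upper bounds on them thus survive both limits.

## II. Entanglement from the Shannon information of the record

### A. Product decomposition

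Let $\gamma$ be the standard Gaussian density. By (S2), the joint density of $(a,b,w)$ is

$$
p(a,b,w)=\gamma(w)\,\Psi(a,b)\,\Psi_{1,w}(a,b).
$$

Hence $\Phi_w=p(a,b|w)/\Psi(a,b)$ is a product function of $a$ and $b$, and $\Psi=\int dw\,p(w)\Phi_w$. The information $I(a,b:w)\le I(Y:w)$ is finite because $Y$ has finite variance.

Introduce a second record $w'=Y'+\xi'$ with independent noise. The density of $(a,b,w,w')$ is $\gamma(w)\gamma(w')\Psi_{1,w}\Psi_{1,w'}$, so $a$ and $b$ are independent given $(w,w')$. Also, $w$ and $w'$ are independent and identically distributed given $(a,b)$. Therefore

$$
I(a:b|w)\le I(a:b,w'|w)=I(a:w'|w)\le I(a,b,w:w')=I(a,b:w).
$$

This is the second inequality in (4).

### B. Interpolation

Define $\eta=\sqrt{p(a|w)p(b|w)}/\Phi_w(a,b)$. For fixed $w$ it is again a product function. Moreover, $\ln\eta$ is integrable, and

$$
-2\,\mathbb E\ln\eta=I(a,b:w)+I(a:b|w). \tag{S4}
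$$

On the strip $0\le\mathrm{Re}\,z\le1$, set

$$
\Xi_z=\int dw\,p(w)\,\Phi_w\,\eta^z .
$$

For $\mathrm{Re}\,z=0$ we have $|\Xi_z|\le\Psi$ pointwise, so $\|\Xi_z\|_2\le1$. For $\mathrm{Re}\,z=1$, each $\Phi_w\eta^z$ is a product function of unit $L^2$ norm, so $\|\Xi_z\|_1\le1$. Everywhere on the strip, $\eta^{\mathrm{Re}\,z}\le1+\eta$ gives $|\Xi_z|\le\Xi_0+\Xi_1\in L^2$. Thus $\Xi_z$ is bounded and continuous in $L^2$, and analytic in the interior.

Write the real Schmidt decomposition $\Psi=\sum_ks_k\,\ell_k\otimes r_k$. For $0<s<1$, put

$$
G_z=\sum_ks_k\max(s_k,s)^{-z}\,\ell_k\otimes r_k .
$$

This kernel has Hilbert–Schmidt norm one for $\mathrm{Re}\,z=0$, and operator norm at most one for $\mathrm{Re}\,z=1$. The bounded analytic function $z\mapsto\int da\,db\,G_z\Xi_z$ therefore has modulus at most one on both edges. By the three-lines theorem, the same holds on the whole strip. For real $0<\theta<1$, this gives

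$$
0\ge\int G_\theta\Xi_\theta-1=\int(G_\theta-\Psi)\,\Xi_\theta+\mathbb E(\eta^\theta-1)\ge\int(G_\theta-\Psi)\,\Xi_\theta+\theta\,\mathbb E\ln\eta .
$$

Divide by $\theta$ and let $\theta\to0$. Since $G_\theta$ is differentiable in $L^2$ and $\Xi_\theta\to\Psi$,

$$
-\sum_ks_k^2\ln\max(s_k,s)\le-\mathbb E\ln\eta .
$$

As $s\to0$, the left side increases to $R_1/2$. Together with (S4), this proves (4). ∎

## III. Entanglement from boundary covariances

Assume that $\mathrm{Cov}_{t,h}(Y_i,Y_i')\le K_i(t)$ for all $h$, with bounded $K_i$. This is the form in which we use (5). Put

$$
\mathcal N(t)=\mathbb E_\xi\,\|\Psi_{t,\sqrt t\,\xi}\|_2,\qquad\mathcal N(0)=1 .
$$

By (S2), $\Psi=\mathbb E_\xi\Psi_{1,\xi}$. Each $\Psi_{1,\xi}$ has rank one, so its trace norm equals its $L^2$ norm. Hence

$$
R_{1/2}=2\ln\|\Psi\|_1\le2\ln\mathcal N(1).
$$

Write $\partial_i=\partial/\partial h_i$ and $\mathcal L=\partial_t+\frac12\sum_i\partial_i^2$. Equation (S2) gives $\mathcal L\Psi_{t,h}=0$. The chain rule for the norm then yields

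$$
\mathcal L\|\Psi_{t,h}\|_2=\frac{\|\Psi_{t,h}\|_2}{2}\sum_i\left[\frac{\|\partial_i\Psi_{t,h}\|_2^2}{\|\Psi_{t,h}\|_2^2}-\frac{\langle\Psi_{t,h},\partial_i\Psi_{t,h}\rangle^2}{\|\Psi_{t,h}\|_2^4}\right]. \tag{S5}
$$

The two halves of the path are conditionally independent given $(a,b)$. So the first term in the bracket is $\mathbb E_{t,h}[Y_iY_i']$, and the second is $\mathbb E_{t,h}[Y_i]\,\mathbb E_{t,h}[Y_i']$. The bracket thus equals $\mathrm{Cov}_{t,h}(Y_i,Y_i')$.

Because $P$ has Gaussian tails, the $L^2$ norms of $\Psi_{t,h}$ and of its derivatives up to second order are $O(e^{|h|^2/2(t+c_0)})$ for some $c_0>0$. We may therefore differentiate under the expectation and integrate by parts. This gives

$$
\mathcal N'(t)=\mathbb E_\xi\big[(\mathcal L\|\Psi_{t,h}\|_2)_{h=\sqrt t\,\xi}\big]\le\frac12\mathcal N(t)\sum_iK_i(t).
$$

Integrating, we obtain $R_{1/2}\le\int_0^1dt\sum_iK_i(t)$. ∎

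## IV. Area law from a gap

### A. Monotone coupling

For every $U$, the density (S1) is log-supermodular, because all couplings between distinct variables are ferromagnetic. Marginals of such a density are again log-supermodular. The conditional law of one coordinate, given any set of others, is stochastically increasing in those others [22].

Generate the coordinates one at a time by applying conditional quantile functions to independent uniform variables on $(0,1)$. Start with the $2N$ coordinates $(a,b)$, using uniform variables $u$, and generate the rest using variables $v$. This represents $P$ as the law of $\phi=\Theta(u,v)$, where every component of $\Theta$ is nondecreasing in every argument.

Let $\tilde u$ be an independent copy of $u$, and put

$$
\tilde\phi=\Theta(\tilde u,v),\qquad D_x(j)=\phi_x(j)-\tilde\phi_x(j).
$$

Let $\tilde Y$ be the vector $Y$ evaluated on $\tilde\phi$. Convexity of the relative entropy, used first over $\tilde u$ and then over $v$, gives

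$$
I(a,b:w)\le\mathbb E\,D_{\rm KL}\big(p(w|u)\,\|\,p(w|\tilde u)\big)\le\tfrac12\,\mathbb E|Y-\tilde Y|^2 .
$$

Since $P$ is translation invariant, every lattice translate of $\Theta$ gives a bound of the same form. We average these bounds and use $(D_x+D_y)^2\le2D_x^2+2D_y^2$. With (4), this yields

$$
R_1\le4|\partial A|\sum_{j=0}^n\delta_j\,\frac1N\sum_x\mathbb E D_x(j)^2. \tag{S6}
$$

### B. Distance between the coupled paths

For a nondecreasing integrable function $q$ and independent uniform variables $u_k,\tilde u_k$,

$$
\mathbb E|q(u_k)-q(\tilde u_k)|=2\int_0^1q(s)(2s-1)\,ds=4\,\mathrm{Cov}(q(u_k),u_k).
$$

Replace $u$ by $\tilde u$ one coordinate at a time, and apply this identity with the other coordinates held fixed. The triangle inequality gives

$$
\mathbb E|D_x(j)|\le4\,\mathrm{Cov}\Big(\phi_x(j),\sum_{k=1}^{2N}u_k\Big).
$$

Now sum over $x$. The variance of $\sum_ku_k$ is $2N/12$. By conditional independence of the two halves,

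$$
\mathrm{Var}\big(\mathbb E[M(j)|u]\big)=\mathrm{Cov}(M(j),M(-j))=:c_j .
$$

The Cauchy–Schwarz inequality therefore gives

$$
\frac1N\sum_x\mathbb E|D_x(j)|\le\sqrt{8c_j/3}. \tag{S7}
$$

Let $\kappa$ be the fourth central moment of $\phi_x$, so that $\mathbb ED_x(j)^4\le16\kappa$. We apply Hölder's inequality, $\mathbb ED^2\le(\mathbb E|D|)^{2/3}(\mathbb ED^4)^{1/3}$, including the average over $x$ in the expectation. Then (S6), (S7), and the limits of Sec. I B give, for all $T\ge0$,

$$
R_1\le4\Big(\frac{128\kappa}3\Big)^{1/3}|\partial A|\int_0^{\beta/2}C_M(\tau)^{1/3}\,d\tau. \tag{S8}
$$

### C. Inserting the gap

In the ground state, every polynomial $F(\phi)$ obeys

$$
\Delta\,\mathrm{Var}(F)\le\langle F\psi,(\boldsymbol H-E_0)F\psi\rangle=\tfrac12\langle|\nabla F|^2\rangle .
$$

Put $\nu=1/(2\Delta)$. The choice $F=M$ gives $\mathrm{Var}(M)\le\nu$, and hence $C_M(\tau)\le\nu e^{-\Delta\tau}$. The choice $F=\phi_x$ gives $\mathrm{Var}(\phi_x)\le\nu$. The choice $F=(\phi_x-\langle\phi_x\rangle)^2$ then gives $\kappa\le4\nu^2+\nu^2$. Inserting these into (S8),

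$$
2S[\boldsymbol\rho_A]\le4\Big(\frac{640}3\Big)^{1/3}\frac{3\nu}{\Delta}\,|\partial A|\le\frac{36}{\Delta^2}|\partial A|,
$$

since $640/3<6^3$. This proves Theorem 1. ∎

## V. Area law up to the critical point

### A. Correlation inequalities

We use three published results on finite ferromagnetic $\phi^4$ measures.

1. **Ding–Song–Sun inequality.** In an arbitrary site-dependent external field, $\mathrm{Cov}(\phi_\alpha,\phi_{\alpha'})$ is at most the zero-field expectation $\langle\phi_\alpha\phi_{\alpha'}\rangle$. This was proved for Ising spins in [23]. It passes to $\phi^4$ measures through the Griffiths–Simon approximation [17,24]. It was first applied to entanglement in [8].

2. **Griffiths inequalities** [24]. At zero field, monomials in the fields have nonnegative expectations and nonnegative covariances.

3. **Infrared bound** [18]. On a periodic lattice with even $L$, let $C_k(\tau)\ge0$ be the autocorrelation of the mode $N^{-1/2}\sum_xe^{ik\cdot x}\phi_x$. For $k\neq0$, its susceptibility obeys $\chi_k=2\int_0^{\beta/2}C_k\,d\tau\le1/\varepsilon(k)$.

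The measure $P_{t,h}$ is a ferromagnetic $\phi^4$ measure, so item 1 removes $h$. The polynomial $|Y|^2+|Y'|^2$ has nonnegative coefficients, so by item 2 the zero-field correlations decrease with $t$. Therefore

$$
\mathrm{Cov}_{t,h}(Y_i,Y_i')\le\mathbb E_{t,0}[Y_iY_i']\le\mathbb E_{0,0}[Y_iY_i']=\delta_j\,\mathrm{Cov}(X_e(j),X_e(-j)).
$$

Equations (5) and (S3) now give (7).

### B. Local susceptibility

Embed the Dirichlet domain $\Lambda$ in a large periodic lattice of even side $L$. The Dirichlet model is obtained by deleting the couplings $-\phi_x\phi_y$ that leave $\Lambda$. By item 2, its correlations are bounded by the periodic ones.

By symmetry we may take $e$ along the first axis. On the periodic lattice,

$$
C_{X_e}=L^{-d}\sum_k(2+2\cos k_1)\,C_k,\qquad C_0(\tau)\le C_0(0)=L^dm_L^2 .
$$

For every finite $s\le\beta/2$, item 3 thus gives, in the Dirichlet model,

$$
2\int_0^sC_{X_e}(\tau)\,d\tau\le8s\,m_L^2+\frac1{L^d}\sum_{k\ne0}\frac{2+2\cos k_1}{\varepsilon(k)}. \tag{S9}
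$$

Let $d\ge3$ and $\mu>\mu_c$. Take $L\to\infty$ along a sequence with $m_L\to0$, and then let $s\to\beta/2$. The ratio $(2-2\cos k_1)/\varepsilon(k)$ averages to $1/d$ over the Brillouin zone, so

$$
\chi[X_e]\le\int\frac{d^dk}{(2\pi)^d}\frac{2+2\cos k_1}{\varepsilon(k)}=4a_d .
$$

With (7), this proves (8) for $\mu>\mu_c$. At fixed $\Lambda$, the state is continuous in $\mu$. Lower semicontinuity of $R_{1/2}$ therefore extends (8) to $\mu=\mu_c$.

For $d=2$, positivity of the correlations gives $\chi_k\le\chi_0=\chi[M]$ on the periodic lattice. Using also $\varepsilon(k)\ge4|k|^2/\pi^2$, we obtain

$$
\frac{\chi[X_e]}4\le\int\frac{d^2k}{(2\pi)^2}\min\Big(\bar\chi,\frac1{\varepsilon(k)}\Big)\le\frac\pi{16}\int_0^8\min\Big(\bar\chi,\frac1y\Big)dy\le\frac\pi{16}\big[1+\ln(1+8\bar\chi)\big].
$$

This completes the proof of Theorem 2. ∎

## VI. Comparison with the free field

The action of $P_{t,h}$ has the form

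$$
\tfrac12\phi^TQ_t\phi+\sum_\alpha g_\alpha(\phi_\alpha),
$$

where $\alpha$ runs over space-time sites and each $g_\alpha$ is convex. Here $Q_t$ is the matrix of the discretized free action with spatial matrix $\mathsf K+t\mathsf P$. It is positive definite and has nonpositive off-diagonal entries, so $Q_t^{-1}$ has nonnegative entries.

Let $\mathsf C$ be the covariance matrix of $P_{t,h}$. Integration by parts gives

$$
(Q_t\mathsf C)_{\alpha\alpha'}+\mathrm{Cov}_{t,h}\big(g_\alpha'(\phi_\alpha),\phi_{\alpha'}\big)=\delta_{\alpha\alpha'} .
$$

The second term is nonnegative by the FKG inequality for log-supermodular densities [22], since $g_\alpha'$ is nondecreasing. Multiplying by $Q_t^{-1}$ shows that $\mathsf C\le Q_t^{-1}$ entrywise, for every $h$.

We may thus take $K_i(t)$ in Sec. III to be the free covariance. The entries of $Q_t^{-1}$ decrease with $t$, so dominated convergence applies to the $t$ integral as $n\to\infty$. A free field with spatial matrix $\mathsf K+t\mathsf P$ has susceptibility matrix $(\mathsf K+t\mathsf P)^{-1}$ at every temperature. Hence

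$$
R_{1/2}\le\frac12\int_0^1dt\;\mathrm{Tr}\big[\mathsf P(\mathsf K+t\mathsf P)^{-1}\big]=\frac12\ln\frac{\det(\mathsf K+\mathsf P)}{\det\mathsf K}.
$$

For the reflection-symmetric free field, each $\Psi_{1,h}$ is a positive rank-one operator once $B$ is identified with $A$. The triangle inequality in Sec. III is then an equality. Gaussian covariances do not depend on $h$, so all later steps are equalities too. Equality survives the limits, because the Schmidt spectra are finite products of geometric sequences whose ratios converge to values below one. This proves Theorem 3. ∎

To obtain (10), write the determinant ratio in (9) as $\det(1+\mathsf G)$, where $\mathsf G$ is the free susceptibility matrix of the variables $X_e$. Hadamard's inequality bounds it by $\prod_e(1+\mathsf G_{ee})$. The Dirichlet Green function is entrywise below that of $\mathbb Z$, so

$$
1+\mathsf G_{ee}\le1+\int_{-\pi}^{\pi}\frac{dk}{2\pi}\,\frac{2+2\cos k}{m^2+2-2\cos k}=\sqrt{1+4/m^2}.
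$$

Equation (10) follows from $R_{1/2}=2S_{1/2}[\boldsymbol\rho_A]$.

## VII. Ising spins

Consider $\boldsymbol H=-\sum_{\langle xy\rangle}\sigma^z_x\sigma^z_y-\Gamma\sum_x\sigma^{\rm x}_x$ with $\Gamma>0$, and identify $\phi=\sigma^z$. Up to a constant, the coupling is the gradient term of (1). The kernel of $e^{\delta\Gamma\sigma^{\rm x}}$ is a ferromagnetic bond in the time direction. Sections I–III, IV A, and IV B therefore apply, with sums over spins in place of integrals.

The three inputs of Sec. V A hold for Ising spins [18,23,24]. Thus Theorem 2 holds, with free boundary conditions in place of Dirichlet ones. The condition $\mu\ge\mu_c$ becomes $\Gamma\ge\Gamma_c$, the threshold for long-range order.

At $T=0$, the total susceptibility $\chi_\infty$ of the infinite lattice is finite throughout the disordered phase, in every dimension [25]. Griffiths' inequalities give $\chi[X_e]\le4\chi_\infty$ for free boundary conditions. Equation (7) then yields $S_{1/2}[\boldsymbol\rho_A]\le\chi_\infty|\partial A|$ for every region.
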